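\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{define}[thm]{Definition}
\newtheorem{THM}{Theorem}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\x}{\mathbf x}
\newcommand{\W}{\mathbf W}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A dimension-free bound on the number of rich lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $n$ points in a complex space of any dimension span at least $n^2/K$ lines with at least $r\ge3$ points each, then $n/K^{O(1)}$ of the points lie in a flat of dimension $O(\log K/\log r)$. Both bounds are optimal up to the absolute constants. When $r$ exceeds a power of $\log K$ this follows from a theorem of Dvir and Gopi. For bounded $r$ it improves exponentially on the dimension $O(K)$ given by the quantitative Sylvester--Gallai theorem. The case $r=3$ is a polynomial Freiman--Ruzsa theorem for collinear triples, and its proof also gives the weak polynomial Freiman--Ruzsa theorem over the integers. We further show that a flat of dimension polylogarithmic in $K$ contains $n/K^{2+\eta}$ points, up to a constant factor, where the exponent $2$ is sharp.

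The proof passes to an extremal distribution on collinear triples and observes a random point through Gaussian noise. We show that, in a suitable norm, the information revealed keeps growing until it is proportional to the dimension.
\end{abstract}

\section{Introduction}

A line is \emph{$r$-rich} for a finite set $V$ if it contains at least $r$ points of $V$. Let $\cL_r(V)$ be the set of these lines. We write $A\lesssim B$ or $A=O(B)$ when $A\le CB$ for an absolute constant $C$, and indicate any other dependence by a subscript. In the plane, rich lines are counted by the Szemer\'edi--Trotter theorem.

\begin{thm}[\cite{ST83,Tot15}]
A set $V$ of $n$ points in $\C^2$ has $|\cL_r(V)|\lesssim n^2/r^3+n/r$ for all $r\ge2$.
\end{thm}

A $d$-dimensional grid has only about $n^2/r^{d+1}$ rich lines. This suggests that every additional dimension should cost a factor of $r$, unless many of the points lie in a smaller flat (affine subspace). Dvir and Gopi conjectured a precise statement of this kind and proved the following.

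\begin{thm}[\cite{DG15}]\label{thm-DG}
If $V$ is a set of $n$ points in $\C^d$ with at most $s$ points in a hyperplane, then
$$|\cL_r(V)|\le d^{O(d)}\left(\frac{n^2}{r^d}+\frac{ns}{r^2}\right).$$
\end{thm}

Because of the factor $d^{O(d)}$, this improves on the trivial bound $n^2/(r(r-1))$ only when $r$ exceeds a power of $d$. In particular, it does not show that collinear triples become rare as the dimension grows. Our main theorem shows that the exponential decay holds for every $r\ge3$, with absolute constants.

\begin{THM}\label{thm-main}
There is an absolute constant $C$ such that the following holds for all $m$ and all $r\ge3$. If $V\subset\C^m$ is a set of $n$ points with $|\cL_r(V)|\ge n^2/K$, then some flat of dimension at most $C\log K/\log r$ contains at least $n/K^C$ points of $V$.
\end{THM}

The dimension is optimal up to the value of $C$. Indeed, for $d\ge2$ and large $N$, the grid $\{1,\dots,N\}^d$ has $n^2/r^{O(d)}$ rich lines, while a hyperplane contains at most $n/N$ of its points. A polynomial loss in the number of points is also necessary, as the example below shows. Our value of $C$ is very large, so for fixed $d$ the theorem does not give the exact exponents conjectured in \cite{DG15}.

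\paragraph*{Counting pairs on rich lines}
For $r=3$ it is enough to count pairs of points, as in the Sylvester--Gallai theorem. In this setting we also find the best exponent for the number of points, if the dimension may be polylogarithmic.

\begin{THM}\label{thm-SG}
Let $V\subset\C^m$ have $n$ points and let $K\ge2$. Suppose that at least $n^2/K$ ordered pairs of distinct points of $V$ span a $3$-rich line. Then:
\begin{enumerate}
\item[(a)] Some flat of dimension $O(\log K)$ contains at least $n/K^{O(1)}$ points of $V$.
\item[(b)] For every $\eta>0$, some flat of dimension $\lesssim_\eta(\log K)^{O_\eta(1)}$ contains $\gtrsim_\eta n/K^{2+\eta}$ points of $V$.
\end{enumerate}
\end{THM}

To see that the exponent $2$ is sharp, take the projective points $e_i-e_j+ue_0$, where $1\le i<j\le M$ and $u$ is an integer with $|u|\le N$, in a generic affine chart. There are about $M^2N$ points and $\gtrsim M^3N^2$ three-point lines, so we can take $K$ of order $M$. A $k$-flat meets at most $\binom{k+2}2$ of the classes $(i,j)$, and so contains $O(k^2n/K^2)$ points.

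\subsection{Related work}

For fixed $d$, the exponent of $r$ in Theorem~\ref{thm-DG} was improved by Hablicsek and Scherr \cite{HS16} over the reals and, with an $n^\eps$ loss, by Zahl \cite{Zah16} over $\C$. Finer incidence bounds are due to Guth and Katz \cite{GK15} in $\mathbb R^3$, Sharir and Solomon \cite{SS17} in $\mathbb R^4$, and Walsh \cite{Wal19} in general. These results need $r$ to be large in terms of the dimension.

The closest results for small $r$ are the quantitative Sylvester--Gallai theorems of \cite{BDWY11,DSW14}. Under the hypothesis of Theorem~\ref{thm-SG} they give $\gtrsim n/K$ points in a flat of dimension $O(K)$. Sharp constants in this linear range were recently obtained by Kroeker and Lund \cite{KL26}. A logarithmic dimension was known when the triples come from a fixed linear equation such as $x+y=2z$. Via the Balog--Szemer\'edi--Gowers theorem, this is the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT25}. Their proof uses sums of independent random variables and reduction modulo $2$. These tools do not apply when each triple satisfies its own linear equation.

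\subsection{Overview of the proof}

We first choose a distribution on collinear triples that maximizes an entropy functional, and call it a \emph{core}. Optimizing such a functional is an idea from \cite{GGMT25}. A core satisfies an entropic Brascamp--Lieb inequality in the sense of \cite{CC09}, and so has a spectral gap. We then put the points in isotropic position \cite{Bar98,For02}, as in \cite{DSW17,KL26}. The spectral gap forces most triples to satisfy a linear relation whose coefficients have modulus close to $1$.

Next we add Gaussian noise to a random point, and let $\phi(t)$ be the information that remains at signal strength $t$. Our tool here is the derivative formula of \cite{GSV05}, used as in the proof of the entropy power inequality in \cite{VG06}. Suppose that the growth of $\phi$ slows down. The Brascamp--Lieb inequality shows that the best estimates of three collinear points nearly satisfy the same relation as the points. Their posterior covariances are then nearly equal (compare \cite{EM20}), and by the spectral gap they are nearly constant. In a suitable norm this constant is small, so the estimate hardly depends on the noise. It is thus a low-entropy function of the point that nearly preserves the relations. We rule out such a function by bounding one mutual information from both sides. It follows that $\phi$ grows until it is proportional to the dimension $d$. This gives both $K\ge e^{cd}$ and an exponential lower bound on the Hilbert function of the points.

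To gain the factor $\log r$, we run the design matrix argument of \cite{DG15} with multiplicities, in the spirit of \cite{DKSS13}. It produces large subsets with a small Hilbert function, to which we apply the preceding bound.

\subsection{Application: A projective Freiman theorem}

\begin{THM}\label{thm-Freiman}
Let $A,B\subset\C^m$ be finite sets with $|B|\le K|A|$, where $K\ge2$. Suppose that the line through any two distinct points $a,a'\in A$ contains a point of $B\setminus\{a,a'\}$. Then some flat of dimension $O(\log K)$ contains at least $|A|/K^{O(1)}$ points of $A$.
\end{THM}

Taking $B=\frac12(A+A)$ recovers \cite[Theorem 1.3]{GGMT25}: a set $A\subset\mathbb Z^m$ with $|A+A|\le K|A|$ has a subset of size $|A|/K^{O(1)}$ and dimension $O(\log K)$. We do not use that theorem. Theorem~\ref{thm-Freiman} shows that it stays true when each midpoint is replaced by an arbitrary third point of the line.

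\subsection{Organization}

Section~\ref{sec-prelim} collects the tools and introduces cores. Theorems~\ref{thm-main}, \ref{thm-SG} and~\ref{thm-Freiman} are proved in Sections~\ref{sec-main}, \ref{sec-SG} and~\ref{sec-Freiman}.

\section{Preliminaries}\label{sec-prelim}

Logarithms are natural, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the Hilbert--Schmidt norm. We work in projective space, and represent a point $x\in\PP^{d-1}$ by a vector $v_x\in\C^d$. For $d\ge3$, a \emph{generic projection} of a finite set to $\PP^{d-1}$ is given by a generic linear map of its vectors to $\C^d$. It preserves the independence of any $d$ or fewer of them. Thus distinct points and lines stay distinct, and a subset that is mapped into a hyperplane lies in a flat of dimension at most $d-2$.

\subsection{Design matrices}

We use the following special case of the rank bound for design matrices with block entries.

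\begin{thm}[\cite{DGOS18}]\label{thm-design}
Let $A$ be a complex matrix made of $b\times b$ blocks, with $n$ block columns. Suppose that every block row has at most $q$ nonzero blocks, every block column has at least $s$ invertible blocks, and any two block columns are both nonzero in at most $t$ block rows. Then $\dim\ker A\le bntq^2/s$.
\end{thm}

\subsection{Hilbert functions}

For a finite $V\subset\PP^{d-1}$, let $\HF_V(j)$ be the dimension of the space of forms of degree $j$, modulo those vanishing on $V$. It is nondecreasing in $j$ and subadditive in $V$.

\begin{lem}\label{lem-HF}
Let $2\le k<d$. If the generic projection of $V\subset\PP^{d-1}$ to $\PP^k$ lies on a hypersurface of degree $k$, then $\HF_V(d)\le\binom{d+k}{k}^2$.
\end{lem}
\begin{proof}
Take generic coordinates $z_1>\dots>z_d$ and the lexicographic order. The ideal of $V$ contains a nonzero form of degree $k$ in $z_{d-k},\dots,z_d$, so its initial ideal contains a monomial of degree $k$ in these variables. By Galligo's theorem \cite[Section 15.9]{Eis95}, this initial ideal is closed under replacing a variable by an earlier one. It therefore contains all monomials of degree $k$ in $z_1,\dots,z_{d-k}$. A monomial of degree $d$ outside it is the product of a monomial of degree less than $k$ in these variables and a monomial of degree at most $d$ in the other $k$. There are at most $\binom{d+k}k$ choices for each factor.
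\end{proof}

\subsection{Isotropic position}

\begin{lem}[\cite{Bar98,For02}]\label{lem-iso}
Let $\nu$ be a finitely supported distribution on $\PP^{d-1}$ that gives every hyperplane measure less than $1/d$. After a linear change of coordinates, unit representatives satisfy $\E_\nu v_xv_x^*=\Id/d$.
\end{lem}
\begin{proof}
Start with any unit representatives. By compactness there are $\zeta>0$ and $q<1/d$ with $\nu(|\ip u{v_x}|<\zeta)\le q$ for all unit vectors $u$. If $M\succ0$ has determinant $1$ and largest eigenvalue $\lambda$, then its smallest eigenvalue is at least $\lambda^{1-d}$, so
$$\E\log(v_x^*Mv_x)\ge(1-qd)\log\lambda+2\log\zeta .$$
Hence the left side attains a minimum over such $M$. The first order condition there says that the vectors $M^{1/2}v_x/|M^{1/2}v_x|$ are as required.
\end{proof}

\subsection{Entropy and Gaussian noise}

We write $H$, $I$ and $D$ for entropy, mutual information and relative entropy. If $0\le f\le1$ and $\E_{\pi_0}f\le\delta<1$, then for every distribution $\pi$,
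\begin{equation}\label{eq-DV}
\E_\pi f\le\frac{D(\pi\|\pi_0)+1}{\log(1/\delta)}.
\end{equation}
This follows from $u\E_\pi f\le D(\pi\|\pi_0)+\log\E_{\pi_0}e^{uf}$ with $u=\log(1/\delta)$.

Let $x$ be a random point of $V$ and let $Y:V\to\C^d$. Let $G$ be an independent standard complex Gaussian vector, so that $\E GG^*=\Id$. Define
$$W_t=\sqrt t\,Y(x)+G,\qquad \phi_Y(t)=I(x;W_t),\qquad F_t(W_t)=\E[Y(x)\mid W_t],$$
and let $\Sigma_Y(t)$ be the covariance matrix of the error $Y(x)-F_t(W_t)$. It is continuous and nonincreasing in $t$. The formula of \cite{GSV05}, in its complex normalization, is
\begin{equation}\label{eq-IMMSE}
\phi_Y'(t)=\tr\Sigma_Y(t).
\end{equation}
Thus $\phi_Y$ is concave and $t\phi_Y'(t)\le\phi_Y(t)$. The matrix version \cite{PV06} says that the gradient of $S\mapsto\phi_{S^{1/2}Y}(t)$ at $S\succ0$ is $tS^{-1/2}\Sigma_{S^{1/2}Y}(t)S^{-1/2}$. Finally, for any random variable $Q$ and any function $g$,
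\begin{equation}\label{eq-est}
\phi_Y(t)\le I(x;Q)+t\,\E|Y(x)-g(Q)|^2 .
\end{equation}
To see this, take $G$ independent of $(x,Q)$, write $I(x;W_t)\le I(x;Q)+I(x;W_t\mid Q)$, and apply \eqref{eq-IMMSE} conditionally on $Q$.

\subsection{A refinement lemma for triple systems}

A \emph{triple system} on $V$ is a family of collinear $3$-subsets of $V$, any two of which share at most one point. Given a distribution $\mu$ on a triple system, let $\x=(x_1,x_2,x_3)$ be a sample from $\mu$ in uniformly random order, and let $\nu$ be the law of $x_1$. In the same way $\mu'$ determines $\nu'$, and so on.

\begin{define}
Let $3/2<p<2$. We call $\mu$ a \emph{$p$-core} if $pD(\nu'\|\nu)\le D(\mu'\|\mu)$ for all $\mu'$.
\end{define}

\begin{lem}\label{lem-core}
Let $T$ be a triple system on $n$ points.
\begin{enumerate}
\item[(i)] Any distribution on $T$ that maximizes $H(\mu)-pH(\nu)$ plus a linear function of $\mu$ is a $p$-core.
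\item[(ii)] If $|T|\ge n^2/K$ and $L=K^{1/(2-p)}$, then there is a $p$-core $\mu_0$ with $\nu_0\le L/n$ everywhere. Moreover, every $\mu$ on $T$ has $I(x_1;x_2)\le2\log L+D(\mu\|\mu_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
At a maximizer $\mu$, the derivative vanishes along distributions supported in the support of $\mu$. For such a distribution $\mu'$, the value at $\mu'$ minus the value at $\mu$ is therefore exactly $pD(\nu'\|\nu)-D(\mu'\|\mu)$. This proves (i).

For (ii), let $\mu_0$ maximize $H(\mu)-pH(\nu)$, with maximum $\log Z$. The uniform distribution shows that $Z\ge n^{2-p}/K$. The first order condition gives $\mu_0(\tau)=Z^{-1}\prod_{y\in\tau}\nu_0(y)^{p/3}$ on the support. Let $x$ have the largest weight $w=\nu_0(x)$. The triples through $x$ are otherwise disjoint and $2p/3>1$, so
$$3w=\sum_{\tau\ni x}\mu_0(\tau)\le Z^{-1}w^{p/3}\sum_y\nu_0(y)^{2p/3}\le Z^{-1}w^{p-1}.$$
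Hence $w\le L/n$ and $\mu_0\le w^p/Z\le L^2/n^2$. Two points determine a triple, so for any $\mu$ we get $I(x_1;x_2)\le2\log n-H(\mu)\le2\log L+D(\mu\|\mu_0)$.
\end{proof}

\begin{lem}\label{lem-expand}
Let $\mu$ be a $p$-core. For every random variable $Q$, all $A,B\subset V$, and every map $f$ from $V$ to a real Hilbert space,
\begin{align}
\frac p3\sum_iI(x_i;Q)&\le I(\x;Q)+\log9,\label{eq-BL}\\
\Pr[x_1\in A,\ x_2\in B]&\le9(\nu(A)\nu(B))^{p/3},\label{eq-SSE}\\
\E\ip{f(x_1)}{f(x_2)}&\le\frac{3-p}{2p}\,\E|f|^2+|\E f|^2.\label{eq-gap}
\end{align}
\end{lem}
\begin{proof}
Let $\pi$ be the law of $\x$, and let $\pi'$ be another law on ordered triples, with marginals $\pi_i'$. Forgetting the order gives a distribution $\mu'$ with $\nu'=\frac13\sum_i\pi_i'$. Since $\pi_i'\le3\nu'$,
$$\frac p3\sum_iD(\pi'_i\|\nu)\le pD(\nu'\|\nu)+p\log3\le D(\pi'\|\pi)+\log9 .$$
Conditioning on $Q$ and averaging gives \eqref{eq-BL}. Conditioning on the event $x_1\in A$, $x_2\in B$ gives \eqref{eq-SSE}.

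For \eqref{eq-gap} we may assume that $f$ is scalar with mean zero. Let $g=\frac13\sum_if(x_i)$ and $\tilde g=\E[g\mid x_1]$. Taking $\mu'=(1+sg)\mu$ with $s\to0$ gives $p\E\tilde g^2\le\E g^2$. Since $\E g^2=\E f\tilde g$, Cauchy--Schwarz gives $\E g^2\le\E f^2/p$. Now expand $\E g^2=\frac13\E f^2+\frac23\E f(x_1)f(x_2)$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

Most of the work goes into the following lemma.

\begin{lem}\label{lem-main}
There are absolute constants $c,C>0$ with the following property. Let $d\ge C$, and let $V\subset\PP^{d-1}$ be a set of $n$ points with a triple system of size at least $n^2/K$. If every hyperplane contains fewer than $n/(dK^C)$ points of $V$, then
$$K\ge e^{cd}\qquad\text{and}\qquad \HF_V(d)\ge e^{cd}.$$
\end{lem}

In its proof, $\eps$ is a sufficiently small absolute constant, and $C$ is sufficiently large in terms of $\eps$. Implied constants do not depend on $\eps$.

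\subsection{A balanced core}

Apply Lemma~\ref{lem-core}(ii) with $p=2-\eps^3$ to get $\mu_0$. Every hyperplane has $\nu_0$-measure less than $1/d$, so we can choose unit vectors with $\E_{\nu_0}v_xv_x^*=\Id/d$. Call a triple \emph{balanced} if it satisfies a relation $\sum_ia_iv_{x_i}=0$ with $\big||a_i|^2-1\big|\le\eps$ for all $i$.

\begin{claim}\label{cla-balanced}
There is a $(2-\eps)$-core $\mu$, supported on balanced triples, with
$$D(\nu\|\nu_0)\le1/\eps\qquad\text{and}\qquad I(x_1;x_2)\le2\eps^{-3}\log K+3/\eps.$$
\end{claim}
\begin{proof}
The Gram matrix of a triple has eigenvalues $0$ and $\frac32\pm s$ for some $s\ge0$. Let $a$ be a null vector with $|a|^2=3$. The Gram matrix differs from $\frac32\Id-\frac12aa^*$ by $s$ in operator norm, and comparing diagonals gives $\big||a_i|^2-1\big|\le2s$. Its squared Hilbert--Schmidt norm is
$$\frac92+2s^2=3+\sum_{i\ne j}|\ip{v_{x_i}}{v_{x_j}}|^2 .$$
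By \eqref{eq-gap} with $f(x)=v_xv_x^*$, each term of the sum has $\mu_0$-mean at most $\frac14+\eps^3$. So $\E s^2\le3\eps^3$, and the balanced triples have $\mu_0$-measure at least $1/2$.

Let $\mu$ minimize $D(\mu\|\mu_0)-(2-\eps)D(\nu\|\nu_0)$ among distributions on the balanced triples in the support of $\mu_0$. It is a $(2-\eps)$-core by Lemma~\ref{lem-core}(i), and the minimum is at most $\log2$. Since $\mu_0$ is a $(2-\eps^3)$-core, $(\eps-\eps^3)D(\nu\|\nu_0)\le\log2$. Hence $D(\nu\|\nu_0)\le1/\eps$ and $D(\mu\|\mu_0)\le3/\eps$. Lemma~\ref{lem-core}(ii) gives the last bound.
\end{proof}

For the rest of the proof of Lemma~\ref{lem-main}, triples are drawn from $\mu$ and points from $\nu$.

\subsection{Observing a triple}

A \emph{coefficient vector} is a function $a=(a_1,a_2,a_3)$ of $\x$ with $\big||a_i|^2-1\big|\le2\eps$ for all $i$. Fix one. For $Y:V\to\C^d$ put
$$h=H(a)+1,\qquad e(Y)=\E\Big|\sum_ia_iY(x_i)\Big|^2,\qquad J_Y(t)=I\big(x_1;\sqrt t\,Y(x_2)+G\big).$$
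The function $J_Y$ is nondecreasing and at most $I(x_1;x_2)$.

We will use noise that nearly satisfies the relation $a$. Let $\eps\le\rho\le\sqrt\eps$ and $\gamma=\frac12-3\rho$. Let $\Gamma$ be the $3\times3$ matrix with unit diagonal and $\Gamma_{ij}=-\gamma\bar a_ia_j$ for $i\neq j$. These entries satisfy $\frac15\le|\Gamma_{ij}|^2\le\frac14$. With $\kappa=1+\gamma(1-2\eps)=\frac32-O(\rho)$ we have $\Gamma\succeq\kappa\Id-\gamma\bar a\bar a^*$. The right side has eigenvalues $\kappa$, $\kappa$ and $\kappa-\gamma|a|^2\ge2\rho$. So $\Gamma$ is positive definite and
\begin{equation}\label{eq-Gamma}
z^*\Gamma^{-1}z\le\frac{|z|^2}\kappa+\frac1\rho\Big|\sum_ia_iz_i\Big|^2\qquad(z\in\C^3).
\end{equation}
Given $\x$, let $(G_1,G_2,G_3)$ be circularly symmetric Gaussian with $\E G_iG_j^*=\Gamma_{ij}\Id$. Each $G_i$ on its own is standard and independent of $\x$.

\begin{claim}\label{cla-observe}
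Let $Y:V\to\C^d$, $\phi=\phi_Y$ and $t>0$. Put $\Err=\rho\phi(t)+te(Y)/\rho+h$. Then
\begin{gather}
\int_0^t\E\Big|\sum_ia_iF_s\big(\sqrt s\,Y(x_i)+G_i\big)\Big|^2ds\lesssim\Err,\label{eq-Cauchy}\\
J_Y(5t/4)\ge\phi(5t/4)-\phi(t)-O(\Err).\label{eq-lower}
\end{gather}
\end{claim}
\begin{proof}
Let $\W_s$ consist of $a$ and the three vectors $W^i=\sqrt s\,Y(x_i)+G_i$, and let $\Phi(s)=I(\x;\W_s)$. Put
$$m_i=\E[Y(x_i)\mid\W_s],\qquad z_i=Y(x_i)-m_i,\qquad g(s)=\sum_i\E|m_i-F_s(W^i)|^2 .$$
By orthogonality and \eqref{eq-IMMSE}, $\sum_i\E|z_i|^2=3\phi'(s)-g(s)$. The vectors $\sum a_im_i$ and $\sum a_iz_i$ are the conditional mean of $\sum a_iY(x_i)$ and its error, so each has second moment at most $e(Y)$. Condition on $a$, multiply the observation by $\Gamma^{-1/2}$, and apply \eqref{eq-IMMSE} and \eqref{eq-Gamma}. This gives $\Phi'(s)\le(3\phi'(s)-g(s))/\kappa+e(Y)/\rho$. As $\Phi(0)=H(a)$,
\begin{equation}\label{eq-Phi}
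\Phi(t)+\frac23\int_0^tg(s)\,ds\le2\phi(t)+O(\Err).
\end{equation}
On the other hand, \eqref{eq-BL} gives $\Phi(t)\ge(2-\eps)\phi(t)-\log9$. So $\int_0^tg\lesssim\Err$. The integrand in \eqref{eq-Cauchy} is $O(e(Y)+g(s))$, which proves \eqref{eq-Cauchy}.

From $x_1$ and $\W_t$ we can compute $G_1$, and hence $W^2-\Gamma_{21}G_1$. Given $\x$, this is $\sqrt t\,Y(x_2)$ plus Gaussian noise of variance $1-|\Gamma_{21}|^2\le4/5$. Adding more noise and rescaling gives $Q=\sqrt{5t/4}\,Y(x_2)+G$, with $G$ standard and independent of $\x$. Therefore
$$\Phi(t)\ge I(x_1;\W_t)+I(x_2;Q\mid x_1)\ge\phi(t)+\phi(5t/4)-J_Y(5t/4).$$
Together with \eqref{eq-Phi}, this proves \eqref{eq-lower}.
\end{proof}

The next claim bounds $J_Y$ from above wherever $\phi_Y$ is nearly constant on a long interval.

\begin{claim}\label{cla-upper}
Let $Y:V\to\C^d$, $\phi=\phi_Y$ and $0<s\le t$. Then
$$J_Y(t)\lesssim\phi(t)-\phi(s)+(\eps+s/t)\phi(t)+se(Y)+h .$$
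\end{claim}
\begin{proof}
Let $Q_1,Q_2$ be $\sqrt t\,Y(x_1)$ and $\sqrt t\,Y(x_2)$ plus \emph{independent} standard noises. Put $Q=(Q_1,Q_2)$, $J=J_Y(t)$ and $J'=I(Q_1;Q_2)\le J$. By the chain rule,
$$I(\x;Q)=2\phi(t)-J',\qquad I(x_1;Q)=I(x_2;Q)=\phi(t)+J-J'.$$
By \eqref{eq-BL}, $\sum_iI(x_i;Q)\le(\frac32+\eps)I(\x;Q)+O(1)$. Substituting gives
$$\tfrac32J\le2J-\tfrac12J'\le(1+2\eps)\phi(t)-I(x_3;Q)+O(1).$$
The estimate $-(a_1F_t(Q_1)+a_2F_t(Q_2))/a_3$ of $Y(x_3)$ has mean square error $O(e(Y)+\phi(t)/t)$. So \eqref{eq-est}, applied to the variable $(Q,a)$, gives $\phi(s)\le I(x_3;Q)+h+O(se(Y)+s\phi(t)/t)$. Combining the last two inequalities proves the claim.
\end{proof}

\subsection{The information keeps growing}

\begin{claim}\label{cla-growth}
Let $X:V\to\C^d$ and $P=\phi_X(1)$. Suppose that
\begin{enumerate}
\item[(i)] some coefficient vector has $e(X)\le\eps^2P$ and $h\le\eps P$;
\item[(ii)] $\Sigma_X(1)\preceq\eps\,\Id$;
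\item[(iii)] $\phi_X(t)\le\sqrt t\,P$ for all $t\le1$.
\end{enumerate}
Then $\phi_X'(1)>P/2$.
\end{claim}
\begin{proof}
Suppose that $\phi_X'(1)\le P/2$. By \eqref{eq-Cauchy} for $X$, with $\rho=\eps$ and $t=2$, there is $s\in[1,2]$ such that the estimator $F=F_s$ of $X$ satisfies
\begin{equation}\label{eq-E}
\E\Big|\sum_ia_iF\big(\sqrt s\,X(x_i)+G_i\big)\Big|^2\lesssim\eps P .
\end{equation}

\emph{Step 1: the estimate hardly depends on the noise.} Write $W=\sqrt s\,X(x)+G$. For each fixed $x$, expand in Hermite polynomials of $G$:
$$F(W)=Y(x)+A_xG+B_x\bar G+R_x(G),$$
where $R_x$ collects the terms of degree at least two. This defines $Y:V\to\C^d$. Let $x'$ be a fresh sample from the posterior law of the point given $W$, and put $\xi=X(x')-F(W)$. Bayes' formula shows that $\partial F/\partial w=\sqrt s\,\E[\xi\xi^*\mid W]$ and $\partial F/\partial\bar w=\sqrt s\,\E[\xi\xi^T\mid W]$. Gaussian integration by parts then gives
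$$A_x=\sqrt s\,\E[\xi\xi^*\mid x],\qquad B_x=\sqrt s\,\E[\xi\xi^T\mid x].$$
So $A_x\succeq0$. If $\xi'$ is an independent copy of $\xi$ given $x$, then $\|B_x\|^2=s\E\ip\xi{\xi'}^2\le s\E|\ip\xi{\xi'}|^2=\|A_x\|^2$. Also, by (ii),
$$\|\E A_x\|^2=s\tr\Sigma_X(s)^2\le\eps P.$$

Given $\x$, the four kinds of terms are orthogonal. So the left side of \eqref{eq-E} is the sum of their four nonnegative contributions. The constant terms contribute $e(Y)$. By Mehler's formula, the terms of degree at least two have pairwise correlations at most $|\Gamma_{ij}|^2\le1/4$ in modulus. They therefore contribute at least
$$\frac12\sum_i\E|a_iR_{x_i}(G_i)|^2\ge\E|R_x(G)|^2.$$
The terms $A_xG$ contribute
$$\sum_i\E|a_i|^2\|A_{x_i}\|^2-\gamma\sum_{i\ne j}\E|a_ia_j|^2\tr(A_{x_i}A_{x_j})\ \ge\ \E\|A_x\|^2-4\|\E A_x\|^2 .$$
Here we used $\tr(A_{x_i}A_{x_j})\ge0$, and the bound $\E\tr(A_{x_1}A_{x_2})\le\frac12\E\|A_x\|^2+\|\E A_x\|^2$ from \eqref{eq-gap}. Since $\|B_x\|\le\|A_x\|$, we conclude that
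\begin{equation}\label{eq-Y}
e(Y)\lesssim\eps P,\qquad\E|F(W)-Y(x)|^2\lesssim\eps P .
\end{equation}
By Jensen's inequality we also have $\E|X-Y|^2\le\phi'_X(s)\le P/2$.

\emph{Step 2: the information in $Y$.} Let $\psi=\phi_Y$. We apply \eqref{eq-est} three times. Estimating $Y$ by $F(W)$ gives
\begin{equation}\label{eq-plateau}
\psi(t)\le2P+O(\eps tP)\qquad(t>0).
\end{equation}
Estimating $Y$ by the posterior mean of $X$ given $\sqrt t\,X+G$, and using (iii), gives
$$\psi(t)\le\phi_X(t)+t\big(P+2\phi_X'(t)\big)\le4\sqrt t\,P\qquad(t\le1).$$
Estimating $X$ by the posterior mean of $Y$ given $Y+G$ gives
$$P\le\psi(1)+\tfrac32\E|X-Y|^2+3\psi'(1)\le4\psi(1)+\tfrac34P .$$
Thus $\psi(2^{-14})\le P/32$ and $\psi(1)\ge P/16$.

\emph{Step 3: the contradiction.} By the last two bounds, some $t\le4/5$ has $\psi(5t/4)-\psi(t)\gtrsim P$. Apply \eqref{eq-lower} to $Y$ with $\rho=\sqrt\eps$. By \eqref{eq-Y} and \eqref{eq-plateau}, $\Err\lesssim\sqrt\eps P$. So $J_Y(1)\gtrsim P$.

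Now let $M$ be a large absolute integer, and take $\eps\le M^{-M}$. By \eqref{eq-plateau}, $\psi(M^M)\lesssim P$. Hence $\psi(M^j)-\psi(M^{j-1})\lesssim P/M$ for some $1\le j\le M$. Claim~\ref{cla-upper} on this interval gives $J_Y(1)\le J_Y(M^j)\lesssim P/M$. This is a contradiction when $M$ is large enough.
\end{proof}

\subsection{Choosing the norm}

We now find a norm in which condition (ii) holds until the information is proportional to $d$.

\begin{proof}[Proof of Lemma~\ref{lem-main}]
Put $\delta=e^{-10/\eps}$. Among Hermitian $S\succ0$ with $\tr S\le d^4$, minimize
$$\int_0^1\phi_{S^{1/2}v}(t)\,\frac{dt}t-\eps\log\det S+\eps(1-\delta)d\log\tr S .$$
This function is at least $-\eps\delta\log\det S$, so a minimizer $S$ exists. Let $\sigma$ be its largest eigenvalue. Put $U(x)=(S/\sigma)^{1/2}v_x$ and $\phi=\phi_U$, and note that $|U|\le1$. The first order condition, multiplied by $S^{1/2}$ on both sides, reads
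$$\int_0^\sigma\Sigma_U(t)\,dt+\big(\eps(1-\delta)d+\lambda\big)\frac S{\tr S}=\eps\,\Id ,$$
where $\lambda\ge0$, and $\lambda=0$ unless $\tr S=d^4$. Both terms on the left are positive semidefinite and $\Sigma_U$ is nonincreasing. Looking at each term, and then taking the trace, we get
\begin{equation}\label{eq-KKT}
t\Sigma_U(t)\preceq\eps\,\Id\quad(t\le\sigma),\qquad\tr S\ge(1-\delta)d\sigma,\qquad\phi(\sigma)=\eps\delta d-\lambda .
\end{equation}

\emph{Small $t$.} By isotropy and \eqref{eq-KKT}, $\E_{\nu_0}(1-|U|^2)\le\delta$. So \eqref{eq-DV} and Claim~\ref{cla-balanced} give $\E_\nu|U|^2\ge4/5$. Let $x'$ be a posterior sample given $\sqrt t\,U(x)+G$. Then $I(x;x')\le\phi(t)\le t$, so the law of $(x,x')$ has relative entropy at most $t+2/\eps$ with respect to $\nu_0\times\nu_0$. Under $\nu_0\times\nu_0$, the mean of $|\ip{U(x)}{U(x')}|$ is at most $d^{-1/2}$. By \eqref{eq-DV} again,
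$$\phi'(t)=\E|U|^2-\E\ip{U(x)}{U(x')}\ge\frac45-\frac{2(t+2/\eps+1)}{\log d}\ge\frac34$$
for all $t\le t_0:=\eps^{-6}$, as $d$ is large. In particular $\phi(1)\ge3/4$, and
\begin{equation}\label{eq-grow}
\phi(t)<2t\phi'(t)
\end{equation}
holds for $0<t\le t_0$.

\emph{Large $t$.} Suppose that $t_0\le t\le\sigma$ and that \eqref{eq-grow} holds on $(0,t)$. We check the conditions of Claim~\ref{cla-growth} for $X=\sqrt t\,U$. The function $\phi(s)/\sqrt s$ increases on $(0,t]$. This gives (iii), and also $P=\phi(t)\ge\frac34\sqrt t$. Condition (ii) is in \eqref{eq-KKT}. For (i), round the coefficients of each balanced relation to the lattice $t^{-1}\mathbb Z[i]$. The result is a coefficient vector with
$$e(X)\le9/t\le\eps^2P,\qquad h=O(\log t)\le\tfrac34t^{1/3}\le\eps P .$$
The claim shows that \eqref{eq-grow} holds at $t$. By continuity it holds on all of $(0,\sigma]$.

If $\sigma\ge1$ we get $\frac34\sqrt\sigma\le\phi(\sigma)\le\eps d$. So in any case $\tr S\le d^3$, and $\lambda=0$. From now on let
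$$X=\sqrt\sigma\,U=S^{1/2}v,\qquad P=\phi_X(1)=\eps\delta d .$$
Since $\sigma\ge P\ge t_0$, this $X$ satisfies (i)--(iii) and $\phi_X'(1)>P/2$.

\emph{The bound on $K$.} Apply \eqref{eq-lower} to $X$ with $\rho=\eps$ and $t=4/5$. By concavity,
$$I(x_1;x_2)\ge J_X(1)\ge\tfrac15\phi_X'(1)-O(\eps P)\ge P/20 .$$
Claim~\ref{cla-balanced} now gives $K\ge e^{cd}$.

\emph{The bound on $\HF_V$.} Let $N$ be the largest size of a subset of $X(V)$ that, for some $R$, lies in a ball of radius $R$ and is $R/10$-separated. Let $W=X/4+G$ and $F=\E[X\mid W]$. By (iii), $I(x;W)\le P/4$, and so $\E|X-F|^2\le4P$. Let $j\ge0$ be the least integer with $|X-F|\le R_j:=2^j\sqrt P$. Then $\E4^j\le17$, so $H(j)=O(1)$. Given $W$ and $j$, fix a maximal $R_j/10$-separated subset of the points of $X(V)$ within $R_j$ of $F$, and let $z$ be its element nearest to $X(x)$. By \eqref{eq-est} with $Q=(W,j,z)$,
$$P\le P/4+O(1)+\log N+17P/100 .$$
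Hence $N\ge e^{P/2}$.

On a separated set of size $N$, consider the matrix $M_{yz}=(1-|y-z|^2/4R^2)^d$. Its diagonal entries are $1$ and its other entries lie in $[0,e^{-d/400}]$. So its rank is at least
$$(\tr M)^2/\|M\|^2\ge\tfrac12\min(N,e^{d/200}).$$
Each column, as a function of $y$, is a combination of products $f\bar g$ of polynomials of degree at most $d$. The vectors $X(x)$ represent the points of $V$ in suitable coordinates, so the rank is at most $((d+1)\HF_V(d))^2$. This gives $\HF_V(d)\ge e^{cd}$.
\end{proof}

\subsection{Longer lines}

The next lemma adapts the argument of \cite[Section 3]{DG15}. Vanishing to order $k$ in $k$ variables replaces the loss $k^{O(k)}$ by $2^{O(k)}$. In exchange, the conclusion is a hypersurface instead of a hyperplane.

\begin{lem}\label{lem-poly}
There is an absolute constant $r_0$ such that the following holds for $r\ge r_0$. Let $k=\lceil10\log K/\log r\rceil$, and let $V\subset\C^k$ have at most $n$ points and at least $n^2/K$ lines that are $r$-rich. Then a nonzero polynomial of degree at most $k$ vanishes at $n/(4^kK)$ or more points of $V$.
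\end{lem}
\begin{proof}
Counting pairs shows that $K\ge r$. Put $M=4^k$ and $\Delta=rn/4K$. We may assume that $\Delta\ge8M$, since otherwise one point suffices. Suppose that every hypersurface of degree at most $k$ contains fewer than $\Delta/2$ points of $V$.

Mark $r$ points on each rich line. Repeatedly delete lines with fewer than $r/4$ remaining marked points, and points marked on fewer than $\Delta$ remaining lines. At most half of the marks are lost, so a nonempty set $V'$ of points survives. A \emph{bundle} at $x\in V'$ is a set of at most $M$ surviving lines on which $x$ is marked, such that no nonzero form of degree $k$ vanishes on all their directions. Its \emph{points} are the at most $Mr$ points of $V'$ marked on these lines.

We construct $s=\lfloor\Delta/4M\rfloor$ bundles at each $x\in V'$, no two at the same $x$ sharing a line. In such a family each point belongs to at most $2n$ bundles. Put $t=\lceil8nM^2r^2/\Delta\rceil$, and call a pair of points \emph{full} if it lies in at least $t$ of the bundles built so far. Each point is in at most $2nMr/t$ full pairs.

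Build a new bundle at $x$ one line at a time. Forbid the at most $\Delta/4$ lines already used at $x$. Also forbid a line if one of its marked points other than $x$ forms a full pair with a point already in the bundle. This excludes at most $2nM^2r^2/t\le\Delta/4$ more lines. Suppose that a nonzero form of degree $k$ vanishes on the directions chosen so far. Its cone with vertex $x$ contains fewer than $\Delta/2$ points, so it misses some permitted line, which we add. The space of such forms shrinks at each step, so after at most $M$ steps we have a bundle. A full pair can enter a new bundle only by lying on one of its lines, which happens at most $r$ times. In the end, every pair lies in at most $t+r$ bundles.

Let $\mathcal F$ be the space of polynomials of degree less than $k(\lceil r/4\rceil-1)$. Then $\dim\mathcal F\ge(r/8)^k$. We have the following property.
\begin{quote}
$(*)$ If $f\in\mathcal F$ vanishes to order $k$ at the points other than $x$ of a bundle at $x$, then $f$ vanishes to order $k+1$ at $x$.
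\end{quote}
Indeed, $f$ vanishes on every line of the bundle. So each homogeneous part of $f(x+\cdot)$ vanishes on their directions, and the parts of degree at most $k$ are zero.

Let $j_xf$ be the vector of derivatives of $f$ of order less than $k$ at $x$. It has at most $M$ entries. By $(*)$, each bundle at $x$ gives an identity $j_xf=\sum_{y\ne x}A_y\,j_yf$ on $\mathcal F$, where the $A_y$ are matrices and $y$ runs over the points of the bundle. Take these identities as the block rows of a matrix. Each block column has $s$ identity blocks. By Theorem~\ref{thm-design}, the kernel has dimension at most
$$Mn(t+r)(Mr)^2/s\lesssim M^6K^4 .$$
For large $r_0$ we have $(r/8)^k\ge M^6r^{k/2}\ge M^6K^5$, which exceeds this dimension. The kernel contains $(j_xf)_{x\in V'}$ for every $f\in\mathcal F$. So some nonzero $f\in\mathcal F$ vanishes to order $k$ on $V'$. Take one of least degree. By $(*)$ it vanishes to order $k+1$ on $V'$, and a nonzero partial derivative of $f$ contradicts minimality.
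\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Again $K\ge r$. Suppose first that $r<2r_0$. Choose one triple on each rich line, and project generically to $\PP^{d-1}$, with $d$ a large constant times $\log K$. Then $K<e^{cd}$, so Lemma~\ref{lem-main} gives a hyperplane with $n/K^{O(1)}$ points. Before the projection these points lie in a flat of dimension less than $d$.

Now let $r\ge2r_0$. Put $r'=\lceil r/2\rceil$, $k=\lceil10\log(2K)/\log r'\rceil$ and $d=\Lambda k$, where $\Lambda$ is a large absolute integer. Project $V$ generically to $\PP^{d-1}$. Call a subset \emph{thin} if its generic projection to $\PP^k$ lies on a hypersurface of degree $k$. One projection is generic for all the finitely many subsets. As long as the remaining points have at least $n^2/2K$ lines that are $r'$-rich, apply Lemma~\ref{lem-poly} in an affine chart of $\PP^k$ to remove a thin subset of size $n/K^{O(1)}$.

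The process stops after $K^{O(1)}$ steps. At least $n^2/2K$ of the original rich lines now contain three removed points. By pigeonholing, a union $V'$ of at most three thin sets carries a triple system of size $n^2/K^{O(1)}$. By Lemma~\ref{lem-HF},
$$\HF_{V'}(d)\le3\big(e(\Lambda+1)\big)^{2k}<e^{cd}$$
when $\Lambda$ is large. So Lemma~\ref{lem-main} gives a hyperplane with $n/K^{O(1)}$ points of $V'$. Before the projection they lie in a flat of dimension less than $d\lesssim\log K/\log r$.
\end{proof}

\section{Proof of Theorem~\ref{thm-SG}}\label{sec-SG}

On a line with $j\ge3$ points, take three disjoint groups of $\lfloor j/3\rfloor$ points. A Latin square on them gives at least $j^2/25$ triples, any two sharing at most one point. So $V$ carries a triple system of size at least $n^2/25K$. Part (a) follows from Lemma~\ref{lem-main}, exactly as in the first case of the proof of Theorem~\ref{thm-main}.

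In part (b), constants may depend on $\eta$. Define $p$ by $1/(2-p)=2+\eta/2$, and put $\theta=p/3\in(1/2,2/3)$. Project generically to $\PP^{d-1}$ with $d$ large, and let $\mu$ be the core from Lemma~\ref{lem-core}(ii), with $L=(25K)^{2+\eta/2}$. A hyperplane of $\nu$-measure at least $1/d$ contains at least $n/(dL)$ points. So it is enough to assume that there is no such hyperplane, and to show that $d\lesssim_\eta(\log K)^{O_\eta(1)}$. Choose unit vectors as in Lemma~\ref{lem-iso}.

We first show that the points of a triple are seldom close. Choose $u$ so that $q=e^{-u^2}$ satisfies $36q^{2\theta-1}\le1/6$. For a standard Gaussian $G$, let $A_G=\{x:|\ip G{v_x}|\ge u\}$. The probability that $x,y\in A_G$ is a continuous function of $|\ip{v_x}{v_y}|$, equal to $q^2$ at $0$ and to $q$ at $1$. Choose $\zeta>0$ so that it is at least $q/2$ on $[1-\zeta,1]$. By isotropy, $\E_G\,\nu(A_G)^2\le2q^2$ for large $d$. So \eqref{eq-SSE} gives
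$$\frac q2\Pr\big[|\ip{v_{x_1}}{v_{x_2}}|\ge1-\zeta\big]\le9\,\E_G\,\nu(A_G)^{2\theta}\le18q^{2\theta}.$$
Thus the triples whose three inner products have modulus below $1-\zeta$ have measure at least $1/2$. Keep only these. In each of them, every vector is a combination of the other two, with coefficients whose moduli sum to at most a constant $B\ge2$.

Repeatedly delete a point $x$, with its triples, if the remaining triples through it have measure less than $\nu(x)/4$. Triples of total measure at least $1/4$ survive, on a set $V'$. For a unit vector $w$ let
$$A_j=\{x\in V':|\ip w{v_x}|\ge B^j/\sqrt d\},\qquad\alpha_j=\nu(A_j).$$
By isotropy, $\alpha_j\le4^{-j}$. Every surviving triple through a point of $A_{j+1}$ has another point in $A_j$. So \eqref{eq-SSE} gives $\alpha_{j+1}/24\le9(\alpha_j\alpha_{j+1})^\theta$, and hence
$$\alpha_{j+1}\lesssim\alpha_j^{\theta/(1-\theta)}.$$
The exponent exceeds $1$, so $\alpha_j\le\exp(-b^j)$ for some $b>1$ and all large $j$. Take the largest $j$ with $B^j\le\sqrt d/2$. It follows that the set
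$$E=\{(x,y)\in V'\times V':|\ip{v_x}{v_y}|\ge1/2\}$$
has $(\nu\times\nu)$-measure at most $\exp(-d^{\beta})$, for some $\beta=\beta(\eta)>0$.

Among three dependent unit vectors, some two have inner product of modulus at least $1/2$, since otherwise their Gram matrix is strictly diagonally dominant. So $\Pr[(x_1,x_2)\in E]\ge1/12$. By \eqref{eq-DV},
$$d^\beta/12\le I(x_1;x_2)+1\le2\log L+1,$$
which is the required bound on $d$. \qed

\section{Proof of Theorem~\ref{thm-Freiman}}\label{sec-Freiman}

We may assume that $|A|\ge2$. To each ordered pair of distinct points $a,a'\in A$, assign a third point $b(a,a')\in B$ of their line. Let $B'$ be the set of points assigned to at least $|A|/4K$ pairs. At most $|A|^2/4$ pairs are assigned outside $B'$, so at least $|A|^2/4$ pairs span a $3$-rich line of $V=A\cup B'$. Since $|A|\le|V|\le2K|A|$, Theorem~\ref{thm-SG}(a) gives a flat $U$ of dimension $O(\log K)$ with $|A|/K^{O(1)}$ points of $V$.

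If half of these points are in $A$, we are done. Otherwise $|A|^2/K^{O(1)}$ pairs have $b(a,a')\in U$. Some fixed $a'$ then has $|A|/K^{O(1)}$ such partners $a$. All of them lie in the flat spanned by $U$ and $a'$. \qed

\end{document}
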